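\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{unremark}{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Em}[1]{\textbf{#1}}

\begin{document}
\title{Local statistics and fluctuations for taut double-dimers, groves and all urban renewal recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-scale behavior of a random Laurent monomial for every recurrence generated by urban renewal on a minimal periodic bipartite graph, with arbitrary periodic weights. The plane divides into polygonal chambers, each with a rank $r$. Away from an algebraic curve, the monomial converges locally to a superposition of $r$ independent dimer Gibbs measures, whose slopes we compute. For critical weights the height fluctuations are the pushforward of a single Gaussian free field under a branched map. The proofs rest on an exact $r\times r$ double contour integral kernel.

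The Aztec diamond has $r=1$. The taut double-dimer model of the hexahedron recurrence has $r=2$, and we obtain its limit shape, local statistics and fluctuations. We also prove that random cube groves converge locally to determinantal spanning forests.
\end{abstract}

\section{Introduction}

\subsection{Overview}

A Laurent polynomial with positive coefficients, evaluated at a positive point, defines a probability measure on its own monomials. For the \emph{octahedron recurrence} this is a random tiling of the Aztec diamond \cite{Sp}. For the \emph{cube recurrence} it is a random cube grove \cite{CS}. For the \emph{hexahedron recurrence}, which contains Kashaev's equation for the Ising model, Kenyon and Pemantle \cite{KP} showed that it is a random \emph{taut} double-dimer configuration. All three recurrences are compositions of urban renewals on a periodic bipartite graph. They belong to an infinite family, the discrete flows of the dimer integrable systems \cite{GK,GI}.

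The first ensemble is understood in great detail, and much less is known about the other two. They are defined by prescribing how long paths connect the boundary. In particular a taut configuration is not a union of two independent dimer covers. The main tool has been to differentiate the recurrence, which gives expectations of single exponents and locates arctic curves \cite{PS,BP,KP,Geo,Mel}. It does not give the law of the configuration inside those curves. Our goal is to find that law, for the whole family at once.

\subsection{Results}

Consider a variable obtained after $N$ steps of such a recurrence from positive periodic initial data, and rescale the initial graph by $1/N$. Finitely many lines cut the plane into chambers. In a chamber of rank $r$, a monomial is encoded by a multiset $m$ of edges covering each vertex $r$ times. To each point $x$ we attach an explicit differential $\omega_x$ on the spectral curve. All but $2r$ of its zeros are forced to be real. The other $2r$ determine $r$ ergodic dimer Gibbs measures, the \emph{phases} at $x$.

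\begin{thm}
For every $x$ outside an algebraic curve, the configuration $m$ near $Nx$ converges in law to the sum of $r$ independent dimer covers, one from each phase at $x$.
\end{thm}

This is Theorem~\ref{local}, and a limit shape theorem follows from it. The $r$ covers cannot in general be separated globally, since the zeros of $\omega_x$ are permuted when $x$ travels around a branch point. The fluctuations record this monodromy.

\begin{thm}
Suppose the spectral curve has genus zero. In a region where all phases are liquid, with zeros $\zeta_1(x),\dots,\zeta_r(x)$ in the unit disk, the centered height function converges to $\pi^{-1/2}\sum_k\Xi(\zeta_k(x))$, where $\Xi$ is a single Gaussian free field on the disk. Convergence is in the sense of joint moments of increments along disjoint paths.
\end{thm}

Theorem~\ref{fluct} gives the cumulants in every genus, and also near points of mixed phase. Both theorems come from an exact formula at finite $N$, Theorem~\ref{main}.

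\subsection{Statistical mechanical interpretations}

In Section~\ref{sec:hex} we identify the two classical ensembles with cases of rank~$2$.

\begin{thm}
For arbitrary positive periodic initial conditions, the taut double-dimer model is the case $r=2$ of Theorems~\ref{main}, \ref{local} and~\ref{fluct}. Random cube groves converge locally, at every unfrozen point off an algebraic curve, to an explicit determinantal spanning forest.
\end{thm}

For the weights that give an arctic circle in \cite{KP}, the temperate zone is the image of the disk under the two-to-one map $\zeta\mapsto-\bar\zeta^2/(1+|\zeta|^4)$. Determinantal spanning forests were constructed by Kenyon \cite{K19} and Sun \cite{Sun}. Kenyon also proved a variational principle for groves, which concerns the macroscopic shape only.

The closest earlier work concerns single dimer covers. Double contour kernels and local limits were obtained for periodic Aztec diamonds by Berggren and Borodin \cite{BB} (see also Boutillier and de Tili\`ere \cite{BT}), and for astroidal zig-zag graphs by Berggren, Borodin and George \cite{BBG}. Our integrand has the same form as in \cite{BT,BBG}. What is new is that the contours range over an $r$-dimensional homology group, and that steepest descent selects a basis which diagonalizes the kernel. The computation of cumulants follows the scheme of \cite{K01,BF,BN}. Determinants for double-dimers with prescribed connections go back to Kenyon and Wilson \cite{KW}, and multiple dimers appear in the cluster expansions of \cite{LM,EMW}. Our proof of the exact formula uses the wedges of Muller and Speyer \cite{MS} and the binary Darboux transformation of soliton theory.

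\section{Dimer model}

\subsection{Definitions}

Let $\Gamma$ be a $\Z^2$-periodic planar bipartite graph. A \Em{zigzag} is a path turning maximally left and right alternately. We draw it as a strand through the midpoints of its edges, with black vertices on its left and white vertices on its right. We assume $\Gamma$ is \Em{minimal}: zigzags are bi-infinite and do not cross themselves, and no two cross twice in the same direction. The \Em{class} of a zigzag is its asymptotic direction.

An edge $e=wb$ lies on a zigzag $T_e$ running from $w$ to $b$ and on a zigzag $T'_e$ running from $b$ to $w$. Put $\epsilon_T(e)=1$ if $T=T_e$, $\epsilon_T(e)=-1$ if $T=T'_e$, and $\epsilon_T(e)=0$ otherwise. After $e$, both zigzags continue along the same face $f_e^+$. The other face at $e$ is $f_e^-$.

Vertices and faces have \Em{labels} $d(\cdot)$, which are formal integer combinations of zigzags. The label vanishes at a base face and increases by $T$ when $T$ is crossed from right to left. Thus
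$$d(b)=d(f_e^+)+T_e=d(f_e^-)+T'_e=d(w)+T_e+T'_e.$$

Number the classes cyclically $1,\dots,\kappa$ by direction. \Em{Gap} $i$ lies between classes $i-1$ and $i$. Let $M_\sigma$ be the set of edges $e$ such that gap $\sigma$ is met in going, with increasing index, from the class of $T_e$ to that of $T'_e$. We identify $M_\sigma$ with its indicator function.

We recall some standard facts \cite{GK,BCT}. The zigzags at a vertex have distinct classes and occur in cyclic order. So for one direction of numbering, which we adopt, every $M_\sigma$ is a dimer cover. These covers correspond to the vertices of the Newton polygon, and each is the only cover of $\Gamma/\Z^2$ with its slope. Each contains $|f|/2-1$ of the $|f|$ edges of any face $f$. The difference $M_{i+1}-M_i$ is the sum of $\epsilon_T$ over class $i$.

\subsection{Urban renewal}

Give the faces variables $A_f>0$ and the edges weights $\nu(e)=1/(A_{f_e^+}A_{f_e^-})$. We assume that the alternating products of $\nu$ around faces are periodic, as they are when $A$ is periodic.

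Suppose a square face has label $D$, black corners $D+T_1,D+T_2$ and white corners $D-T_3,D-T_4$. These four zigzags have distinct classes. The neighboring faces have labels $D_{ij}=D+T_i-T_j$ and variables $A_{ij}$, for $i\in\{1,2\}$ and $j\in\{3,4\}$. \Em{Urban renewal} replaces the square by one with label $D'=D+T_1+T_2-T_3-T_4$, where
\begin{equation}\label{ur}
A_DA_{D'}=A_{13}A_{24}+A_{14}A_{23}.
\end{equation}
Vertex splitting and contraction change neither face labels nor variables.

Let $J$ be the label of a face reached by finitely many moves. Its variable is a Laurent polynomial
$$A_J=\sum_c a_c\prod_fA_f^{c_f},\qquad \sum_fc_f=1,$$
and the coefficients $a_c$ are positive by \cite{LS}. The \Em{random monomial} is the exponent vector $c$, chosen with probability $a_c\prod_f A_f^{c_f}/A_J$.

\subsection{Wedges}

For edges $e,e'$ put
$$j(e,e')=1_{e=e'}+\sum_T\epsilon_T(e)\epsilon_T(e')\,1\{e'\text{ comes after }e\text{ on }T\}.$$
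As a function of $e'$ this is the flow along a bi-infinite path, so it sums to zero at every vertex. Hence there is a unique function $\chi_e$ on faces with
$$\chi_e(f_e^+)=1,\qquad \chi_e(f^+_{e'})-\chi_e(f^-_{e'})=j(e,e').$$
This is the downstream wedge of \cite{MS}. If $T_e$ and $T'_e$ cross only at $e$, it is the indicator of the faces right of $T_e$ and left of $T'_e$. For a function $y$ on edges write $y(\partial f)=\sum_{e\in\partial f}y(e)$.

\begin{lemma}\label{wedge}
\begin{enumerate}[(i)]
\item For faces $f,g$ we have $\sum_{e\in\partial g}\chi_e(f)=|g|/2-1+1_{f=g}$.
\item If $y$ has finite support and sums to zero at every vertex, then $\sum_f\chi_e(f)\,y(\partial f)=y(e)$.
\end{enumerate}
Periodicity is not needed here.
\end{lemma}

\begin{proof}
Let $y_g(e)=1_{g=f_e^+}-1_{g=f_e^-}$. At each corner of $g$ a zigzag arrives along an edge with $y_g=1$ and leaves along an edge with $y_g=-1$. Grouping terms by corners gives
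$$\sum_{e\in\partial g}j(e,e')=y_g(e'),\qquad\sum_{e'\in\partial g}j(e,e')=-y_g(e).$$
By the first identity the two sides of (i) differ by a constant, and they agree at $f=g$. For (ii) it suffices to take $y=y_g$. The left side is then $\sum_{e'}y_g(e')(\chi_e(f_{e'}^+)+\chi_e(f_{e'}^-))=-\sum_{e'\in\partial g}j(e,e')=y_g(e)$.
\end{proof}

\subsection{The spectral curve}

Let $\Sigma$ be the normalized spectral curve of the weights, and $g$ its genus. Its real locus consists of circles $O_0,\dots,O_g$, which cut it into two planar halves exchanged by conjugation. Each zigzag has an \Em{angle} on $O_0$. There are finitely many angles, and the classes occupy disjoint arcs in their cyclic order. We regard labels also as divisors on $\Sigma$. Let $\Sigma^+$ be the closed half around which the classes are numbered clockwise.

Let $\theta$ be the theta function, which is periodic and positive on $\R^g$. Let $E(\alpha,u)\sim u-\alpha$ be the prime form and $E_D(u)=\prod_\alpha E(\alpha,u)^{D_\alpha}$. A divisor $D$ of degree zero on $O_0$ has real Abel image, and $|E_D|$ is single-valued. For $t\in\R^g$ define
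\begin{gather*}
\psi_b(u)=\frac{\theta(t+d(b)-u)}{E_{d(b)}(u)},\qquad
\phi_w(v)=\theta(t+d(w)+v)\,E_{d(w)}(v),\\
S_D(u,v)=\frac{\theta(t+D+v-u)}{\theta(t+D)\,E(v,u)}\,\frac{E_D(v)}{E_D(u)},\qquad
K_e=\frac{E(T'_e,T_e)}{\theta(t+d(f_e^+))\,\theta(t+d(f_e^-))}.
\end{gather*}
Let $K$ be the white-by-black matrix with entries $K_e$. The Szeg\H{o} kernel $S_D(u,v)\sim1/(u-v)$ transforms like $\psi$ in $u$ and like $\phi$ in $v$, and $\psi_b\phi_w$ is a meromorphic one-form. In genus zero, $\theta=1$ and $E(\alpha,u)=u-\alpha$.

\begin{proposition}[\cite{Fock,BCT,KOS}]\label{fock}
There is $t\in\R^g$ for which the following hold.
\begin{enumerate}[(i)]
\item $K$ is gauge equivalent to a Kasteleyn matrix for $\nu$, and this remains true after local moves. We have $K\psi=0$, $\phi K=0$, and Fay's identity
\begin{equation}\label{fay}
K_e\psi_b(u)\phi_w(v)=S_{d(f_e^+)}(u,v)-S_{d(f_e^-)}(u,v).
\end{equation}
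\item After a gauge change by signs, $K$ is periodic, $\psi_{b+n}=z^n\psi_b$ and $\phi_{w+n}=z^{-n}\phi_w$ for $n\in\Z^2$. Here $z=(z_1,z_2)$ parametrizes the spectral curve. It is an immersion off the angles, and $d\log z_1/d\log z_2$ is not real in the interior of $\Sigma^+$.
\item Each $p\in\Sigma^+$ other than an angle has an inverse $G_p$ of $K$. For a path $\gamma$ from $p$ to $q$ in $\Sigma^+$,
\begin{equation}\label{dG}
G_q(b,w)-G_p(b,w)=\frac1{2\pi\ii}\int_{\gamma-\bar\gamma}\psi_b\phi_w .
\end{equation}
\item $G_p$ is the Fourier inverse of $K$ on the torus $\log|z|=B$, where $B=\log|z(p)|$. For real $p$, one may take any $B$ in the adjacent component of the complement of the amoeba. In particular $G_p(b+n,w)=O(e^{B\cdot n})$. It is the kernel of an ergodic Gibbs measure $\mu_p$, which is liquid for interior $p$, gaseous on $O_1,\dots,O_g$ and frozen on $O_0$. In gap $\sigma$ it is the point mass at $M_\sigma$.
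\end{enumerate}
\end{proposition}

The sign in \eqref{dG} can be checked from the fact that $K_e\psi_b\phi_w$ has residue $1$ at $T_e$.

Given a finite set $F$ of edges and $\lambda\in(\C^*)^F$, let $\delta$ be the change in $K$ when $K_e$ is multiplied by $\lambda_e$ for each $e\in F$. Write $\lambda^m=\prod_{e\in F}\lambda_e^{m(e)}$. To say that $G_p$ is the kernel of $\mu_p$ means that
\begin{equation}\label{gf}
\E_{\mu_p}\lambda^m=\det(1+\delta G_p).\qquad\text{In particular}\quad\det(1+\delta G_\sigma)=\lambda^{M_\sigma}.
\end{equation}
Far out in the component belonging to a gap $\sigma$, the Fourier inverse is the geometric series around $M_\sigma$. Thus $G_\sigma(b,w)$ is the finite sum, over alternating paths from $w$ to $b$, of the product of $1/K_e$ over the steps in $M_\sigma$ (white to black) and $-K_e$ over the other steps (black to white).

\section{Picturing contours via arcs in a disk}

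\subsection{The kernel}

Glue a disk to $\Sigma^+$ along each of $O_1,\dots,O_g$. Glue a half-disk along each arc of $O_0$ between consecutive angles. We call the added pieces \Em{cells}. The result is a closed disk $\Delta$ with the angles on its boundary. Extend $G_p$ and $\mu_p$ to be constant on each cell. For an arc $\gamma$ in $\Delta$, let $\hat\gamma$ be $\gamma\cap\Sigma^+$ minus its conjugate. Then \eqref{dG} holds throughout $\Delta$, with the integral taken over $\hat\gamma$.

Let $Q$ be a nonempty set of gaps. For $\sigma\in Q$ mark points $v_\sigma,u_\sigma$, in clockwise order, on the outer side of the half-disk of $\sigma$. A \Em{$u$-arc} joins two of the $u_\sigma$ and a \Em{$v$-arc} joins two of the $v_\sigma$. Their boundaries span vector spaces $H_Q$ and $H_Q^*$ of dimension $|Q|-1$. These are dual under the intersection number $\langle\gamma,\gamma^*\rangle=\sum_p\epsilon(p)$, where $\epsilon(p)=1$ if $\gamma$ crosses $\gamma^*$ at $p$ from left to right, and $\epsilon(p)=-1$ otherwise.

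For $D$ of degree zero, and a $u$-arc and a $v$-arc in general position, define
\begin{multline}\label{kernel}
\K^D(\gamma,\gamma^*)(b,w)=\sum_{p\in\gamma\cap\gamma^*}\epsilon(p)\,G_p(b,w)\\
-\frac1{(2\pi\ii)^2}\int_{u\in\hat\gamma}\int_{v\in\hat\gamma^*}\psi_b(u)\,S_D(v,u)\,\phi_w(v).
\end{multline}

\begin{lemma}\label{homotopy}
Formula \eqref{kernel} defines a bilinear form on $H_Q\times H_Q^*$. It is unchanged if an endpoint slides along $\partial\Delta$ without meeting a pole of the integrand or an endpoint of the other arc.
\end{lemma}

\begin{proof}
Fix a simple arc $\gamma^*$. The Cauchy integral
$$\eta(u)=\frac1{2\pi\ii}\int_{\hat\gamma^*}S_D(v,u)\phi_w(v)$$
is holomorphic off $\hat\gamma^*$ and the angles. Its left boundary value exceeds its right one by $\phi_w(u)$. Subtract from $\psi_b\eta/2\pi\ii$ its pullback under conjugation. The result is closed and restricts to zero on the real locus. It therefore has a primitive $h$ on each side of $\gamma^*$ in $\Delta$, locally constant on cells. By \eqref{dG} we can choose the two constants so that $h_{\rm left}-h_{\rm right}=G_p(b,w)$ along $\gamma^*$. Then \eqref{kernel} equals $h(\text{start of }\gamma)-h(\text{end of }\gamma)$. The same argument applies with the two arcs exchanged.
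\end{proof}

In dual bases, $\K^D$ is a block matrix $\K^D_Q$. Equivalently, it is an operator from $H_Q^*$-valued functions on white vertices to such functions on black vertices. By Proposition~\ref{fock}, $K\K^D_Q$ and $\K^D_QK$ are identities. Put
$$\rho_Q(D)=\det(1+\delta\K_Q^D)\prod_{\sigma\in Q}\lambda^{-M_\sigma},$$
and write $\rho(D)$ when $Q$ consists of all gaps.

\subsection{Removing gaps}

Say that $D$ is \Em{signed on $F$} if each class has been declared positive or negative so that, for all white and black endpoints $w,b$ of edges of $F$,
$$d(w)\ge D\ \text{ on positive classes},\qquad d(b)\le D\ \text{ on negative classes}.$$
The integrand in \eqref{kernel} then has no pole in $v$ at positive angles and no pole in $u$ at negative angles. By comparing degrees, both signs occur. A \Em{descent} is a gap that follows a positive class and precedes a negative one.

\begin{lemma}\label{reduce}
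If $D$ is signed on $F$ and $Q$ is the set of descents, then $\rho(D)=\rho_Q(D)$.
\end{lemma}

\begin{proof}
Let $\sigma',\sigma$ be consecutive elements of a set $Q'$ of gaps, with only negative classes between them. Let $\gamma$ run from $u_{\sigma'}$ to $u_\sigma$ close to $\partial\Delta$. Then $\hat\gamma$ consists of small circles around negative angles, and any $v$-arc can be drawn to meet $\gamma$ only in the cell of $\sigma$. So $\K^D(\gamma,\cdot)=\langle\gamma,\cdot\rangle G_\sigma$ on the endpoints of $F$. Hence $\K^D_{Q'}$ is block triangular there, with diagonal blocks $G_\sigma$ and $\K^D_{Q'\setminus\sigma}$. By \eqref{gf}, $\rho_{Q'}=\rho_{Q'\setminus\sigma}$.

The same argument with a $v$-arc removes $\sigma$ when only positive classes lie between $\sigma$ and its successor in $Q'$. Now remove first the gaps that follow negative classes, and then the remaining gaps that precede positive classes.
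\end{proof}

\section{Main formula}

\begin{theorem}\label{main}
Let $J$ be signed on $F$. Let $Q$ be the set of descents and $r=|Q|-1$. For the random monomial $c$ of $A_J$ put
\begin{equation}\label{mdef}
m(e)=\sum_{\sigma\in Q}M_\sigma(e)-\sum_fc_f\chi_e(f).
\end{equation}
Then
\begin{equation}\label{maineq}
\E\,\lambda^m=\det(1+\delta\K_Q^J).
\end{equation}
Moreover $m\ge0$ on $F$, and $m$ sums to $r$ at each vertex whose edges all lie in $F$. The exponents are recovered by $c_f=r(|f|/2-1)-m(\partial f)$.
\end{theorem}

We prove this by showing that $A_D\rho(D)$ solves the recurrence, and then finding its initial values.

\begin{lemma}\label{darboux}
At each urban renewal, the numbers $A_D\rho(D)$ satisfy \eqref{ur}.
\end{lemma}

\begin{proof}
Let $\psi_i,\phi_j$ belong to the corners $D+T_i$ and $D-T_j$. By \eqref{fay},
$$S_{D_{ij}}-S_D=\psi_i\otimes\phi_j/s_{ji},$$
where the $1/s_{ji}$ are the entries of $K$ on the square, with alternating signs. The Kasteleyn sign rule and the definition of $\nu$ give
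\begin{equation}\label{ratio}
[s_{31}s_{42}:-s_{41}s_{32}]=[A_{13}A_{24}:A_{14}A_{23}].
\end{equation}

We claim that $S_{D'}-S_D=\sum_{i,j}(s^{-1})_{ij}\,\psi_i\otimes\phi_j$. The left side is regular on the diagonal, and its poles in the first variable are bounded by $D+T_1+T_2$. Since $\theta(t+D)\neq0$, Riemann--Roch shows that it has the form $\sum_i\psi_i\otimes\xi_i$. Let $\ell_j$ extract the coefficient, in the first variable, of the lowest order allowed by $D$ at $T_j$. It annihilates $S_{D_{ij}}$, so it can be normalized to satisfy $\ell_j\psi_i=s_{ji}$ and $\ell_jS_D=-\phi_j$. It also annihilates $S_{D'}$, so $\sum_is_{ji}\xi_i=\phi_j$. This proves the claim.

Let $\Omega_D=1+\delta\K^D$. Integrating these identities gives column vectors $x_j$ and row vectors $y_i$ with
$$\Omega_{D_{ij}}=\Omega_D+x_jy_i/s_{ji},\qquad\Omega_{D'}=\Omega_D+\sum_{i,j}(s^{-1})_{ij}\,x_jy_i.$$
For generic $\lambda$ put $s'_{ji}=s_{ji}+y_i\Omega_D^{-1}x_j$. Then $\rho(D_{ij})/\rho(D)=s'_{ji}/s_{ji}$ and $\rho(D')/\rho(D)=\det s'/\det s$. Expand $\det s'$ and use \eqref{ratio} and \eqref{ur}.
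\end{proof}

\begin{lemma}\label{initial}
For every face $f$ of $\Gamma$ we have $\rho(d(f))=\prod_{e\in F}\lambda_e^{-\chi_e(f)}$.
\end{lemma}

\begin{proof}
The zigzags of class $i$, together with the strips between them, partition the vertices into \emph{levels}, which we order from right to left. On any edge the level of the white end is at least that of the black end, with equality on edges of $M_i$ and $M_{i+1}$. So the level never decreases along the paths contributing to $G_i$ or $G_{i+1}$. Let $\gamma_i$ run from $u_i$ to $u_{i+1}$ close to $\partial\Delta$. These arcs span $H_Q$ and sum to zero.

\smallskip\noindent\emph{Step 1: $\rho(d(f))$ does not vanish on $(\C^*)^F$.}
Suppose $x=-\K^{d(f)}\delta x$. We must show that $x=0$. Applying $K$ gives $(K+\delta)x=0$. The components $x_i=\langle\gamma_i,x\rangle$ sum to zero, and by \eqref{kernel}
$$(1+G_{i+1}\delta)x_i=h_i,\qquad h_i(b)=\sum_{\alpha\text{ of class }i}\operatorname{Res}_\alpha\psi_b\,\eta .$$
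Here $\eta$ is a sum of Cauchy integrals of $S_{d(f)}$ and does not depend on $b$. The form $\psi_b\eta$ is regular at the angles of class $i$ whenever $d(b)\le d(f)$ on that class. The operator $G_{i+1}\delta$ has finite rank, and by \eqref{gf} the operator $1+G_{i+1}\delta$ is invertible. Its inverse is a polynomial in $G_{i+1}\delta$. So neither it nor its inverse lowers the minimal level of the support of a function.

If $\eta$ vanishes identically near the angles of class $i$, then $x_i=0$. Otherwise, move $b$ to the left. Each zigzag of class $i$ raises the pole order of $\psi_b$ at one angle by exactly one. So there is a first such zigzag $Z_i$ on which $\psi_b\eta$ has a pole of class $i$. This pole is unique and simple, and $f$ is right of $Z_i$. Thus the minimal level of the support of $h_i$, and hence of $x_i$, is $Z_i$. At a white vertex of $Z_i$, the equation $(K+\delta)x_i=0$ now involves only the two neighbors on $Z_i$. Therefore $x_i$ is nonzero at every black vertex of $Z_i$.

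Suppose at least one $Z_i$ is defined. The face $f$ is right of all of them. So some edge $wb$ separates a face right of all of them from a face that is not. By the formulas for labels, $b$ lies on one $Z_i$ and is right of all the others. Then $\sum_ix_i(b)\ne0$, a contradiction. Hence $x=0$.

\smallskip\noindent\emph{Step 2: the exponents.}
A Laurent polynomial without zeros on the torus is a monomial. So $\rho(d(f))=\prod\lambda_e^{-\chi'_e(f)}$, and differentiating at $\lambda=1$ gives, for $e=wb$,
$$\chi'_e(f)=\sum_\sigma M_\sigma(e)-K_e\tr\K^{d(f)}(b,w).$$
Let $e'=w'b'$. The basis dual to $\gamma_1,\dots,\gamma_{\kappa-1}$ consists of the arcs from $v_1$ to $v_{i+1}$. By \eqref{fay} the change in the double integral across $e'$ factors, and \eqref{dG} gives
$$\chi'_e(f_{e'}^+)-\chi'_e(f_{e'}^-)=K_eK_{e'}\sum_{i=1}^\kappa(G_{i+1}-G_i)(b,w')\;G_{i+1}(b',w).$$
(The terms containing the factor $-G_1(b',w)$ telescope to zero.)

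The $i$th term vanishes unless $w,b,w',b'$ all have the same level for class $i$. It also vanishes if this level is a strip, since $M_i=M_{i+1}$ there. Suppose the level is a zigzag $T$. Gauge $K$ to be $1$ on $T$, and number its edges $e_{2k}=w_kb_k$ and $e_{2k+1}=b_kw_{k+1}$. Then
$$G_{i+1}(b_l,w_k)=(-1)^{l-k}1_{l\ge k},\qquad(G_{i+1}-G_i)(b_l,w_k)=(-1)^{l-k}.$$
For $e=e_a$ and $e'=e_{a'}$ the term is $(-1)^{a+a'}1_{a'>a}+1_{a=a'\text{ even}}$. Summing over $i$ gives $j(e,e')$.

It remains to check one value. Take $F=\{e\}$ and let $T_e$ have class $i$. Then $d(f_e^+)$ is signed on $F$, with class $i$ positive and all others negative. Lemma~\ref{reduce} gives $\chi'_e(f_e^+)=M_{i+1}(e)=1$. So $\chi'_e=\chi_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the last two lemmas, $A_J\rho(J)$ is the Laurent polynomial $A_J$ evaluated at the initial values $A_f\prod_e\lambda_e^{-\chi_e(f)}$. So $\rho(J)=\E\prod_e\lambda_e^{-\sum_fc_f\chi_e(f)}$, and Lemma~\ref{reduce} gives \eqref{maineq}.

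The right side of \eqref{maineq} is a polynomial, so $m\ge0$ on $F$. If $\lambda_e=\lambda$ on the edges at one vertex and $\lambda_e=1$ elsewhere, it equals $\lambda^r$, because $\K_Q^J$ inverts $K$. This gives the vertex sums. The formula for $c_f$ follows from Lemma~\ref{wedge}(i).
\end{proof}

\section{Limit shapes}

\subsection{Chambers and phases}

Let $J_N$ be labels of faces reached by local moves, whose divisors are linear in $N$ up to a bounded error. Iterating any discrete flow of the dimer integrable system produces such a sequence; see \cite{GI} for the classification of these flows. For $x\in\R^2$ and a fixed face $f$ put
$$D_x=\lim_{N\to\infty}\frac{d(f+\lfloor Nx\rfloor)-J_N}N,\qquad U_x=-\log|E_{D_x}|,\qquad\omega_x=-d\log E_{D_x}.$$
Then $\omega_x=\omega_0+x\cdot d\log z$. The function $U_x$ is harmonic off the angles and invariant under conjugation.

The zigzags of one class keep their linear order under local moves. So the coefficients of $D_x$ on class $i$ are positive multiples of one affine function of $x$. The $\kappa$ lines on which these functions vanish cut the plane into open \Em{chambers}. Fix a chamber. For $x$ in it and $N$ large, $J_N$ is signed on the edges near $Nx$, with the signs of $D_x$. The number $r$ is the \Em{rank} of the chamber. We have $U_x=+\infty$ at positive angles and $U_x=-\infty$ at negative angles.

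A point $x$ of the chamber is \Em{regular} if all zeros of $\omega_x$ are simple. The forms $d\log z_1$ and $d\log z_2$ have no common zero off the angles. By Bertini's theorem, the irregular points lie on an algebraic curve.

Let $x$ be regular. On each of $O_1,\dots,O_g$ the function $U_x$ has an even number of critical points, at least two. On an arc between consecutive angles of equal sign it has an odd number, and on the other $2r+2$ arcs it has an even number. If a circle or arc has $2a$ more than the minimum (two, one or zero), we count its cell $a$ times as a \Em{phase} at $x$. Each zero of $\omega_x$ in the interior of $\Sigma^+$ is also a phase.

If there are $n_0$ angles, then $\omega_x$ has $2g-2+n_0$ zeros, while the minima add up to $2g+n_0-2r-2$. So there are exactly $r$ phases $p_1(x),\dots,p_r(x)$.

\subsection{Local statistics}

\begin{theorem}\label{local}
Let $x$ be regular. As $N\to\infty$, the process $\big(m(e+\lfloor Nx\rfloor)\big)_e$ converges in law to the sum of $r$ independent dimer covers with laws $\mu_{p_1(x)},\dots,\mu_{p_r(x)}$.
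\end{theorem}

By Lemma~\ref{homotopy}, we may let $u$-arcs end anywhere on the part of $\partial\Delta$ spanned by a run of negative angles, and $v$-arcs anywhere on a run of positive angles. The next lemma supplies the right bases.

\begin{lemma}\label{thimbles}
There are dual bases of $u$-arcs $\gamma_1,\dots,\gamma_r$ and $v$-arcs $\gamma_1^*,\dots,\gamma_r^*$, and real numbers $\tau_k$, with the following properties.
\begin{enumerate}[(i)]
\item $\gamma_k$ meets $\gamma_l^*$ only if $k=l$. They then cross once, transversally, at the point $p_k$ or in the cell $p_k$.
\item Except at that crossing, $U_x<\tau_k$ on $\gamma_k\cap\Sigma^+$ and $U_x>\tau_k$ on $\gamma_k^*\cap\Sigma^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
All critical points of $U_x$ are nondegenerate saddles. An interior one has two descending and two ascending gradient lines. A local minimum along the real locus sends one descending line into the interior of $\Sigma^+$, and a local maximum sends one ascending line. Perturb the gradient field slightly, away from the real locus and the critical points, so that none of these lines runs into another critical point. Then descending lines end at negative angles, ascending lines end at positive angles, and the two kinds meet only at a common starting point.

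For an interior phase $p_k$, let $\gamma_k$ consist of its descending lines and $\gamma_k^*$ of its ascending lines. Put $\tau_k=U_x(p_k)$.

Next regard each cell as a convex polygon whose vertices are the critical points on its boundary. For a half-disk between angles of opposite signs, add the two angles as vertices. For a half-disk between angles of equal sign, add one vertex on the outer side, with value $\pm\infty$ according to that sign. Minima and maxima now alternate, and a cell counted $a$ times has $a+1$ of each.

If $a\ge1$, choose an adjacent minimum $q_2$ and maximum $q_3$ whose values are closest. Let $q_1,q_2,q_3,q_4$ be consecutive. Then
$$U_x(q_4)\le U_x(q_2)<U_x(q_3)\le U_x(q_1).$$
Choose $\tau_k$ between the middle two values. Let $\gamma_k$ be the chord $q_2q_4$ prolonged by descending lines, and $\gamma_k^*$ the chord $q_1q_3$ prolonged by ascending lines. (An endpoint with infinite value needs no prolongation.) Delete $q_2$ and $q_3$ and repeat in the remaining polygon, in which minima and maxima still alternate. This gives $a$ pairs, and each chord crosses only its partner.

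We have produced $r$ pairs. Orient them so that the intersection matrix is the identity. They are then dual bases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Use these bases in Theorem~\ref{main}, with $b$ and $w$ within bounded distance of $Nx$. The first term of \eqref{kernel} is $1_{k=l}G_{p_k}(b,w)$.

In the second term the theta factors are bounded uniformly in $N$. The divisors $d(b)-J_N$ and $d(w)-J_N$ equal $ND_x+O(1)$. So for some constant $C$ the double integral is at most
$$Ce^{N(\tau_k-\tau_l)}\int_{\hat\gamma_k}\int_{\hat\gamma_l^*}e^{(N-C)(U_x(u)-\tau_k)}\,e^{(N-C)(\tau_l-U_x(v))}\,\frac{|du|\,|dv|}{\operatorname{dist}(u,v)}.$$
The last integral tends to zero by Lemma~\ref{thimbles} and dominated convergence. The prefactor $e^{N(\tau_k-\tau_l)}$ is removed by a diagonal conjugation. Hence \eqref{maineq} tends to $\prod_k\det(1+\delta G_{p_k})$, and \eqref{gf} finishes the proof.
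\end{proof}

\begin{corollary}[limit shape]\label{shape}
Let $\varphi$ be continuous with compact support in a chamber, and let $e$ be an edge. Then, in $L^1$,
$$\frac1{N^2}\sum_{n\in\Z^2}\varphi(n/N)\,m(e+n)\longrightarrow\int\varphi(x)\sum_{k=1}^r\mu_{p_k(x)}(e)\,dx .$$
\end{corollary}

\begin{proof}
Replace $m(e+n)$ by its average over an $R\times R$ block of translates. For fixed $R$ this changes the sum by $o(1)$. At a regular point $x$, the $L^1$ distance from the block average to $\sum_k\mu_{p_k(x)}(e)$ tends to zero as $N\to\infty$ and then $R\to\infty$. This follows from Theorem~\ref{local} and the ergodicity of each $\mu_{p_k}$. Almost every $x$ is regular and $0\le m\le r$, so bounded convergence applies.
\end{proof}

\subsection{Fluctuations}

The \Em{height increment} along a dual path is $\sum\pm m(e)$ over the edges crossed, with sign $+$ for a step from $f_e^-$ to $f_e^+$. Since the vertex sums of $m$ are constant, the centered increment depends only on the endpoints.

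By Proposition~\ref{fock}(ii), each interior point $\zeta\in\Sigma^+$ is a zero of $\omega_x$ for exactly one $x=X(\zeta)$. The liquid phases at $x$ are the points $\zeta_k(x)$ of $X^{-1}(x)$.

\begin{theorem}\label{fluct}
Let $\mathcal O$ be either the set of regular points of a chamber at which all phases are liquid, or a sufficiently small neighborhood of any regular point. Take $q\ge2$ disjoint polygonal paths in $\mathcal O$. Let $h_j$ be the height increment along $N$ times the $j$th path, and let $C_j$ be the sum of all lifts of that path under $X$. Then the joint cumulant of $h_1,\dots,h_q$ is
\begin{equation}\label{cum}
-\frac1{(2\pi\ii)^q}\int_{\hat C_1}\!\cdots\!\int_{\hat C_q}\ \sum_\varsigma\prod_{j=1}^qS_{J_N}(u_{\varsigma(j)},u_j)+o(1),
\end{equation}
where $\varsigma$ runs over $q$-cycles.

In genus zero, $\E\prod_j(h_j-\E h_j)$ converges to the corresponding moment of the increments of $\pi^{-1/2}\sum_{\zeta\in X^{-1}(x)}\Xi(\zeta)$. Here $\Xi$ is the Dirichlet Gaussian free field on $\Sigma^+$.
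\end{theorem}

\begin{proof}
Write $\K=\K_Q^{J_N}$. By \eqref{maineq}, the joint cumulant of $m$ at distinct edges $e_j=w_jb_j$ is
\begin{equation}\label{trace}
(-1)^{q-1}\sum_\varsigma\tr\prod_jK_{e_j}\K(b_j,w_{\varsigma(j)}),
\end{equation}
with the product taken in the order of the cycle. In the trace we may use a different pair of dual bases for each $j$. We use those of Lemma~\ref{thimbles} at a point $x_j$ with $e_j=Nx_j+O(1)$.

\smallskip\noindent\emph{The kernel at two distant points.}
Let $b=Nx+O(1)$ and $w=Ny+O(1)$, with $x\ne y$. We estimate $\K(\gamma_k(x),\gamma_l^*(y))(b,w)$ in units of $e^{N(\tau_k(x)-\tau_l(y))}$. These units cancel in \eqref{trace}.

Suppose first that both phases are liquid. The two saddles are distinct, so after a small deformation the arcs cross transversally and away from both. A crossing $p$ contributes $O(e^{N(U_x(p)-U_y(p))})$ by Proposition~\ref{fock}(iv). This is exponentially small in our units. Laplace's method applied to the double integral gives
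\begin{equation}\label{laplace}
-\frac1{(2\pi\ii)^2}\sum_{u,v}\psi_b(u)\,S_{J_N}(v,u)\,\phi_w(v)\,a(u)a^*(v)+o(1/N).
\end{equation}
Here $u$ is $\zeta_k(x)$ or its conjugate, $v$ is $\zeta_l(y)$ or its conjugate, and $a,a^*=O(N^{-1/2})$ are the Gaussian integrals along the two contours. Write $\omega_x=d\Phi_x$ in a local coordinate. At a saddle $\zeta=\zeta_k(x)$ our orientations give
\begin{equation}\label{gauss}
a(\zeta)a^*(\zeta)=-\frac{2\pi\ii}{N\Phi_x''(\zeta)},\qquad a(\bar\zeta)a^*(\bar\zeta)=\frac{2\pi\ii}{N\Phi_x''(\bar\zeta)}.
\end{equation}
Near a given pair $(x,y)$ the contours need to be moved only near the saddles. So the estimates are uniform on the paths, by compactness.

Phases that are not liquid occur only when $\mathcal O$ is a small neighborhood of a point $x_0$. For such a phase keep the arcs of $x_0$. Put $\tau_k(x)=\tau_k(x_0)+B\cdot(x-x_0)$, with $B$ inside the corresponding component of the complement of the amoeba. The inequalities of Lemma~\ref{thimbles}(ii) then hold with a uniform margin on $\mathcal O$. The only crossings in cells have $k=l$. Their contribution is exponentially small, as one sees by moving $B$ slightly in Proposition~\ref{fock}(iv). So every entry involving such a phase is negligible.

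\smallskip\noindent\emph{Summation along the paths.}
Fix a large $R$ and a face $f$. Cut each dual path into blocks of length about $R$ whose ends are translates of $f$, and use a single $x_j$ for each block. The boundedly many leftover edges contribute $O(1/N)$. Insert \eqref{laplace} in \eqref{trace}. The edge $e_j$ enters only through a factor
$$K_{e_j}\psi_{b_j}(u)\phi_{w_j}(v)\,a(u)a^*(v),$$
where $u,v\in\{\zeta,\bar\zeta\}$ for one and the same $\zeta=\zeta_k(x_j)$. By \eqref{fay}, the signed sum over a block from $f'$ to $f'+n$ telescopes to
$$\big(z(u)^nz(v)^{-n}-1\big)\,S_{d(f')}(u,v)\,a(u)a^*(v).$$

If $v=\bar u$ this is $O(1/N)$ uniformly in $R$. There are $O(N/R)$ blocks on each path, so all terms with such a factor contribute $O(1/R)$ in total.

If $v=u$ it equals $n\cdot(\log z)'(u)\,a(u)a^*(u)$. Differentiating $\Phi_x'(\zeta)=0$ gives $\Phi_x''(\zeta)\,d\zeta=-dx\cdot(\log z)'(\zeta)$. With $dx=n/N$, formula \eqref{gauss} shows that the block sum is $2\pi\ii\,d\zeta$ at $u=\zeta$, and $-2\pi\ii\,d\bar\zeta$ at $u=\bar\zeta$.

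What remains is a Riemann sum for \eqref{cum}. The factors $E_{J_N}$ cancel around each cycle, so the integrands and their derivatives are bounded uniformly in $N$. Letting $N\to\infty$ and then $R\to\infty$ proves \eqref{cum}.

In genus zero take $\Sigma^+$ to be the upper half-plane. The integrand is $\sum_\varsigma\prod_j(u_{\varsigma(j)}-u_j)^{-1}$, which vanishes for $q\ge3$ \cite{K01}. For $q=2$ the integral is the double increment, along $C_1$ and $C_2$, of $\frac1{2\pi^2}\log|(\zeta-\bar\zeta')/(\zeta-\zeta')|$. This is $1/\pi$ times the Green's function.
\end{proof}

\begin{unremark}
In positive genus the Szeg\H{o} kernel depends on $N$ through the point $t+J_N$ of the real torus, so \eqref{cum} need not converge. For the Aztec diamond this dependence is the discrete Gaussian component found by Berggren and Nicoletti \cite{BN}.
\end{unremark}

\section{The hexahedron and cube recurrences}\label{sec:hex}

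Place positive periodic initial conditions on the stepped surface whose vertices $y\in\Z^3$ satisfy $0\le y_1+y_2+y_3\le2$. Each square has a top corner, a bottom corner and two \emph{middle} corners. Consider the value at an apex $\mathbf v=(N/3)(1,1,1)+O(1)$. It depends only on the initial values in the triangle below $\mathbf v$. Points $x$ of the rescaled triangle have barycentric coordinates $\xi_i=\lim(\mathbf v_i-y_i)/N>0$. Let $U$ be the part of the initial solid lying in the orthant below $\mathbf v$.

For each recurrence the graph $\Gamma$ has two opposite zigzags along every strip of squares cut by a plane $y_i=\text{const}\in\Z+\frac12$, and it is minimal. We call their classes $\pm i$, where $+i$ has larger $y_i$ on its left. The cyclic order is $+1,-3,+2,-1,+3,-2$, up to reversal. The coefficients of $D_x$ on class $\pm i$ are positive multiples of $\mp\xi_i$. So the signs alternate, and \emph{the triangle is a chamber of rank $2$}.

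\subsection{Taut double-dimers}

For the hexahedron recurrence $\Gamma$ is the 4-6-12 graph. It has a quadrilateral in each square, with one edge cutting off each corner, and a leg across each side. The same rule on $\partial U$ defines a graph $\Gamma(U)$. Let $m_U$ consist of all legs and all edges cutting off middle corners. When $U$ is the full orthant, this is the initial configuration $m_0$ of \cite{KP}.

Taut configurations are the double-dimer covers $\tilde m$ of $\Gamma(U)$ that agree with $m_0$ far away and have the same connections at infinity. By \cite[Theorem~4.1]{KP}, the value at $\mathbf v$ is the sum of their weights
$$2^{\#\text{loops}}\prod_fA_f^{c_f(\tilde m)},\qquad c_f(\tilde m)=|f|-2-\tilde m(\partial f).$$

\begin{theorem}\label{taut}
On the edges of the triangle farther than a fixed distance from its boundary, $\tilde m$ equals the configuration $m$ obtained from $c(\tilde m)$ by \eqref{mdef}. Hence Theorems~\ref{main}, \ref{local}, \ref{fluct} and Corollary~\ref{shape} hold for random taut configurations, with $r=2$.
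\end{theorem}

\begin{proof}
Both configurations have vertex sums $2$, so it suffices to treat an edge $e$ of a quadrilateral. Its zigzags cross only once. So $\chi_e$ is the indicator of a quadrant, which is the same in $\Gamma$ and $\Gamma(U)$. On lattice points it is a function of two of the three coordinates, and in this way $\chi_e(\mathbf v)$ is defined.

The exponent $c_f(m_U)$ vanishes on quadrilaterals. At a lattice point it is the number of squares having that point as top or bottom corner, minus $2$. For the full orthant this is the indicator of $\mathbf v$. Removing a cube changes it by alternating signs on the eight corners, and these sum to zero against any function of two coordinates. Thus $\sum_fc_f(m_U)\chi_e(f)=\chi_e(\mathbf v)$. Lemma~\ref{wedge}(ii), applied to $\tilde m-m_U$, gives
$$\tilde m(e)=m_U(e)+\chi_e(\mathbf v)-\sum_fc_f(\tilde m)\chi_e(f).$$

It remains to see that $m_U(e)+\chi_e(\mathbf v)=\sum_{\sigma\in Q}M_\sigma(e)$. A zigzag through $e$ has positive class exactly when $\mathbf v$ is on its right. So $\chi_e(\mathbf v)=1$ exactly when $T_e$ is positive and $T_e'$ is negative. The three edges at a vertex share the six gaps, and the leg takes three of them.

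If $e$ cuts off a middle corner, its two classes have equal sign and enclose two gaps, one of which is a descent. Both sides then equal $1$. Otherwise its classes enclose a single gap, which is a descent exactly when $\chi_e(\mathbf v)=1$.
\end{proof}

This includes the Ising specialization of the initial conditions in \cite{KP}.

\begin{example}\label{circle}
Take the initial values $3^{k^2/2}$ at vertices of height $k$ and $2\sqrt3$ at squares. The alternating products agree with those of the edge weights $2$ on legs, $\sqrt3$ at middle corners and $1$ elsewhere. These are the distances between sixth roots of unity. So $\Sigma^+$ is the unit disk, and class $\pm i$ has angle $\pm a_i$, where $a_1,a_2,a_3$ are the cube roots of unity. With $Z=\sum\xi_ia_i$,
$$\omega_x=\sum_i\frac{2\xi_ia_i\,du}{u^2-a_i^2}=2\,\frac{Zu^4+u^2+\bar Z}{u^6-1}\,du .$$
The circle $|Z|=1/2$ is inscribed in the triangle. Outside it the local limit is the frozen configuration $M_\sigma+M_{\sigma+3}$ for a pair of opposite gaps. For $0<|Z|<1/2$ there are two liquid phases $\pm\zeta$, where
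$$Z=-\frac{\bar\zeta^{\,2}}{1+|\zeta|^4}.$$
The two local dimer covers exchange places when $Z$ circles the center. The fluctuations are $\pi^{-1/2}(\Xi(\zeta)+\Xi(-\zeta))$.
\end{example}

\subsection{Cube groves}

A cube grove contains one diagonal of each square of $\partial U$, and any two groves with the same apex differ in finitely many squares. By \cite{CS}, the solution of the cube recurrence is $g_{\mathbf v}=\sum\prod_yg_y^{\deg(y)-2}$, summed over groves. A grove is determined by its \emph{horizontal} diagonals, those joining middle corners. These are edges of the triangular lattice.

Now $\Gamma$ is the Temperley graph, which joins the center of each square to its four corners. Its faces are the lattice edges $yy'$. With $A_{yy'}=g_yg_{y'}$, adding a cube is a composition of four urban renewals \cite{GK}. Under $\mu_p$, the horizontal diagonals with one half covered form the \Em{determinantal spanning forest} of phase $p$ \cite{K19,Sun}. Its kernel is the transfer current of the Laplacian, expanded on the torus with field $B$.

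In the gauge given by the conductances, the spectral curve is symmetric under $z\mapsto z^{-1}$. Replacing $B$ by $-B$ transposes the transfer current, and so leaves the forest measure unchanged.

\begin{theorem}\label{grove}
Let $x$ be a regular point of the triangle with a liquid or gaseous phase $p$. Then the random cube grove near $Nx$ converges in law to the determinantal spanning forest of phase $p$.
\end{theorem}

\begin{proof}
The symmetry exchanges opposite classes, so it sends $\omega_x$ to $-\omega_x$. The pair of phases is therefore invariant under $B\mapsto-B$. Either the two phases are exchanged, or both are the phase with $B=0$. In both cases they give the same forest measure. Fix a finite set of squares, and let $P(\lambda)$ be the generating polynomial of their horizontal diagonals under this measure.

Apply Theorem~\ref{local} to $A_J=g_{\mathbf v}g_{\mathbf v+(1,0,0)}$. For a square $s$, let $m_s$ be the sum of $m$ over the two halves of its horizontal diagonal. The generating polynomial of the $m_s$, on our set of squares translated to $Nx$, tends to $P^2$.

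The two strips through $s$ cut the surface into four quadrants. Let $q$ be the indicator of the one containing the top corner of $s$, and put
$$L_s=\sum_{yy'}\big(q(y)+q(y')\big)\,c_{yy'}.$$
Substituting $A_{yy'}=g_yg_{y'}$ shows that the $L_s$ are jointly distributed as $\sum_yq(y)(\deg(y)-2)$, added over two independent groves, one for each factor of $A_J$. In any square other than $s$, the two diagonals have equally many ends in the quadrant. So this sum is a constant minus the number of the two groves that contain the horizontal diagonal of $s$.

On the other hand, any two monomials of a cluster variable differ by a monomial in the alternating products around faces \cite{FZ}. By Lemma~\ref{wedge}(ii), the corresponding difference $m-m'$ then has finite support and zero vertex sums, and $c_f-c'_f=-(m-m')(\partial f)$. In $L_s-L_s'$, the edge from the center of a square to its corner $y$ has coefficient $-2q(y)-q(y')-q(y'')$, where $y'y''$ is the other diagonal. The zero vertex sums cancel the terms $2q(y)$, and also all squares except $s$. So $L_s$ is a constant minus $m_s$.

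Along a subsequence, the generating polynomials of the two groves therefore have limits $P_1,P_2$ with $P_1P_2=\lambda^aP^2$ for some integer vector $a$. In a liquid or gaseous phase every edge has positive probability, so each variable occurs in $P^2$ with both exponents $0$ and $2$. Hence $a=0$. The polynomials $P_1$ and $P_2$ have degree at most one in each variable, so they are square-free. Thus $P_1=P_2=P$.
\end{proof}

For uniform groves the conductances are constant and the angles are again the sixth roots of unity. So the phase at $Z$ is the point $\zeta$ of Example~\ref{circle}.

\subsection{Open questions}

We have not treated irregular points. What are the scaling limits at a branch point of $X$, and at the arctic curve when two phases freeze together? Our results also concern only edge multiplicities and heights. What is the scaling limit of the long paths of a taut configuration?

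\end{document}
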